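\documentclass[11pt]{article}
\usepackage[top=27mm,bottom=27mm,left=22mm,right=22mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PG}{\operatorname{PG}}
\newcommand{\supp}{\operatorname{supp}}

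\title{The Classification of MDS Codes of Length $q+1$\\ in Characteristic at Least Five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The projective Reed--Solomon code of dimension $k$ over $\F_q$ is an MDS
code of length $q+1$ whose generator columns form a normal rational curve.
Segre asked in 1955 for which $k$ and $q$ it is the only such code, and
Ball and Lavrauw conjectured that it is whenever $6\le k\le q-5$.
In a fixed odd characteristic, earlier results cover $O(\sqrt q)$ dimensions.
In this paper, we answer Segre's question in every characteristic $p\ge5$:
for all $2\le k\le q-1$, every linear $[q+1,k]$ MDS code is equivalent to the
projective Reed--Solomon code. The MDS conjecture in these characteristics
follows. In characteristic three we prove the same classification when
$\min\{k,q+1-k\}\le q/3$, and we leave the middle third of the dimensions open.
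The proof attaches a family of residue functionals to the code.
A homological argument shows that one of them does not factor through the
$(p-1)$-st power of a natural nilpotent operator. An $\mathfrak{sl}_2$
identity turns this into quadratic relations among the columns, and
Castelnuovo's lemma then produces the curve.
\end{abstract}

\section{Introduction}
Let $\F_q$ be the field with $q$ elements and let $p$ be its characteristic.
A linear $[n,k]$ code over $\F_q$ is \emph{maximum distance separable} (MDS)
if any $k$ columns of a generator matrix are linearly independent.
The columns then form an \emph{$n$-arc} in the projective space $\PG(k-1,q)$.
Two MDS codes are monomially equivalent exactly when their arcs are
projectively equivalent.

For $2\le k\le q-1$, the \emph{projective Reed--Solomon code} evaluates the
binary forms of degree $k-1$ at the $q+1$ points of the projective line.
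Its arc is
\[
\{[s^{k-1}:s^{k-2}t:\cdots:t^{k-1}]:[s:t]\in\PG(1,q)\},
\]
and every projective image of this set is called a \emph{normal rational curve}.

In 1955, Segre~\cite{SegreCurves} asked how large an arc can be, and for
which $k$ and $q$ every $(q+1)$-arc is a normal rational curve.
The expected answer to the first question is the MDS conjecture.
For $q$ odd, it says that $n\le q+1$ whenever $2\le k\le n-2$.
The second question asks for the extremal objects. Other $(q+1)$-arcs are known
for $q$ even and $k\in\{3,4,q-3,q-2\}$. For $q$ odd, the only other known example
is Glynn's arc in $\PG(4,9)$~\cite{Glynn}. Ball and Lavrauw proposed the
following answer~\cite[Conjecture~22 in the arXiv version]{BLsurvey}.

\begin{conjecture}[Ball--Lavrauw]\label{conj:BL}
If $6\le k\le q-5$, then every $(q+1)$-arc in $\PG(k-1,q)$ is a normal
rational curve.
\end{conjecture}

\subsection{Related Work}

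Segre settled the classification for odd $q$ when $k=3$~\cite{SegreOvals}
and when $k=4$~\cite{SegreCurves}. Results on large planar arcs, combined with
projection, extend it to dimensions of order $\sqrt q$ in each fixed odd
characteristic. This line of work includes Thas~\cite{Thas}, Kaneta and
Maruta~\cite{KM}, Voloch~\cite{Voloch}, and Ball and Lavrauw~\cite{BLplanar}.
Ball~\cite{Ball} introduced a linear-algebra method that applies when $k\le p$.
See \cite[Theorem~36]{BLsurvey} for the classification it gives.

More is known about the length. Ball~\cite{Ball} proved the MDS conjecture
for $k\le p$, and Ball and De Beule~\cite{BDB} reached $k\le2p-2$ over
non-prime fields. Chowdhury~\cite{Chowdhury} expressed these arguments through
weighted inclusion matrices. Fan~\cite{Fan} recently proved her rank conjecture
and deduced the MDS conjecture for odd $q$ and
\[
k\le\frac{(p-2)q+6p-10}{2p-3},
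\]
as well as in the dual dimensions. For fixed $p$, this leaves a positive
proportion of the dimensions uncovered. Chen and Huang~\cite{CHmds} proved the
MDS conjecture for even $q$. Neither paper classifies the arcs of size $q+1$.

A special case of the classification appears in the study of deep holes.
A deep hole of a full-length Reed--Solomon code gives a $(q+1)$-arc with a
marked point, and the projection from that point lies on a normal rational
curve. The Cheng--Murray conjecture~\cite{CM} says that, apart from known
exceptions, such an arc is itself a normal rational curve.
Fang~\cite{Fang} proved this conjecture, and Chen and Huang~\cite{CHdeep}
independently proved it for large $q$. Fang's paper is our starting point.
Here we drop the assumption that any projection of the arc is known.

\subsection{Main Result and Proof Outline}

\begin{theorem}\label{thm:main}
Let $q$ be a power of an odd prime $p$, and let $2\le k\le q-1$. Suppose that
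$p\ge5$, or that $p=3$ and $\min\{k,q+1-k\}\le q/3$.
Then every $(q+1)$-arc in $\PG(k-1,q)$ is a normal rational curve.
Equivalently, every linear $[q+1,k]$ MDS code over $\F_q$ is monomially
equivalent to the projective Reed--Solomon code.
\end{theorem}

Thus Conjecture~\ref{conj:BL} holds in every characteristic $p\ge5$, and in
these characteristics there are no exceptions in the extreme dimensions either.
Glynn's arc shows that some restriction is needed when $p=3$.
We do not know whether it is the only exception there.
The classification also determines the maximum length.

\begin{corollary}\label{cor:mds}
If $p\ge5$, then every linear $[n,k]$ MDS code over $\F_q$ with
$2\le k\le n-2$ has $n\le q+1$.
\end{corollary}

The proof has three steps. By duality we may take $k\le(q+1)/2$.

First, we attach to the arc a family of linear functionals $\lambda_\kappa$
on the forms of degree $k-1$ in variables $z_a$, one variable for each point.
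The index $\kappa$ assigns a multiplicity to each point. Every functional kills
the multiples of $e=\sum_az_a$, and every linear relation among the points gives
a relation among the functionals. Multiplicities zero and one recover
relations of the kind used by Ball. Multiplicity two supplies the additional
information needed in the middle dimensions.

Second, we prove a nonvanishing theorem. On the relevant quotient rings we have
$e^p=0$, so any functional that factors through $e^{p-1}$ kills the multiples
of $e$ for a trivial reason. We show that our functionals cannot all be of this
kind, even if multiplicity two is allowed only on $k-3$ prescribed points.

Third, we show that a functional not of this kind forces a quadratic relation
on a projection of the arc. An exchange lemma produces enough of these
relations to put the whole projection on a normal rational curve.
Since the $k-3$ points were arbitrary, the theorem follows.

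\medskip
\noindent\emph{Ideas taken from earlier work.}
In the second step we alternate between $e$, $e^{p-1}$ and an exterior
boundary map. This strategy is due to Fan~\cite{Fan}, who used it with
multiplicities at most one to exclude $(q+2)$-arcs. The use of multiplicity two
was suggested by the first-order identities for the tangent envelope in
\cite{Fang} and~\cite{CHmds}. The construction of the functionals combines the
description of linear stresses by square-free monomials~\cite{Lee} with the
trace of Frobenius~\cite{BK}. Section~\ref{sec:curves} and
Lemma~\ref{lem:strings} are classical, and we include their short proofs.
The only external result used in the proof of Theorem~\ref{thm:main} is
Segre's theorem~\cite{SegreOvals}: for odd $q$, every $(q+1)$-arc in
$\PG(2,q)$ is a conic.

\subsection{Organization}

Section~\ref{sec:curves} gives criteria for an arc to lie on a normal rational
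curve. Section~\ref{sec:functionals} constructs the functionals, and
Section~\ref{sec:nonvanishing} proves the nonvanishing theorem.
Section~\ref{sec:quadratic} derives the quadratic relations and the exchange
lemma. Section~\ref{sec:completion} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:mds}.

\section{Normal Rational Curves and Quadratic Relations}\label{sec:curves}
In this section, we recall how to recognize a subset of a normal rational curve.

We represent an arc in dimension $d$ by vectors $v_a\in\F_q^d$, $a\in A$, any
$d$ of which are independent, and we refer to it by its index set $A$.
The arc is \emph{classical} if its points lie on a normal rational curve.
For $T\subseteq A$ with $|T|\le d-2$, the \emph{projection} $A/T$ is the arc
formed by the images of the $v_a$, $a\notin T$, in
$\F_q^d/\langle v_t:t\in T\rangle$. For $R\subseteq A$, put
\[
\cL_R=\Bigl\{\xi\in\F_q^R:\sum_{a\in R}\xi_av_a=0\Bigr\}\subseteq\F_q^A.
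\]
Any $d+1$ indices support a relation with no zero coefficient.
The vectors orthogonal to $\cL_A$ are the \emph{codewords} $(\eta(v_a))_{a\in A}$,
where $\eta$ is a linear form. A nonzero codeword has at most $d-1$ zeros.

Given a $d$-subset $B\subseteq A$, write
\[
v_a=\sum_{b\in B}m_{ab}v_b\quad(a\notin B),
\qquad M_B=(m_{ab}^{-1})_{a\notin B,\ b\in B}.
\]
All minors of $(m_{ab})$ are nonzero. In particular $M_B$ is defined, and if it
has at least two rows and two columns, then no two rows and no two columns are
proportional. The next lemma is the Cauchy-matrix criterion of Roth and
Seroussi~\cite{RS}. We write $[y,y']$ for the determinant of two vectors in a plane.

\begin{lemma}\label{lem:cauchy}
Let $d\ge2$ and $|A|\ge d+2$, and let $B\subseteq A$ have size $d$.
Then $A$ is classical if and only if $M_B$ has rank at most two.
\end{lemma}

\begin{proof}
Suppose that $A$ is classical, with parameters $y_a\in\F_q^2$.
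Lagrange interpolation gives $m_{ab}^{-1}=\alpha_a\beta_b[y_a,y_b]$ for some
scalars $\alpha_a,\beta_b$, so the rank is at most two.

Conversely, if the rank is at most two, write $m_{ab}^{-1}=[y_a,y_b]$ with
$y_a,y_b\in\F_q^2$. The vectors $y_b$, $b\in B$, are pairwise independent. Hence
\[
y\longmapsto\sum_{b\in B}\Bigl(\prod_{b'\in B\setminus\{b\}}[y,y_{b'}]\Bigr)v_b
\]
parametrizes a normal rational curve. For every $a\in A$, its value at $y_a$ is
a nonzero multiple of $v_a$.
\end{proof}

\begin{corollary}\label{cor:glue}
Let $A$ be an arc in dimension $d\ge2$.
\begin{enumerate}
\item If two classical subsets of $A$ share at least $d+2$ points, then their
union is classical.
\item If $|A|\ge d+2$, then $A$ is classical if and only if the arc of the dual
code is classical.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), choose $B$ in the intersection. Two further common points give two
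independent rows of $M_B$, and these span the rows belonging to either subset.
For (ii), the matrix of the dual arc for the basis $A\setminus B$ is
$-M_B^{\mathsf T}$.
\end{proof}

A \emph{quadratic relation} on $A$ is a vector $c\in\F_q^A$ with
$\sum_ac_a\,v_a\otimes v_a=0$. An arc of $2d$ points in dimension $d$ is
\emph{self-associated} if it has a quadratic relation with no zero coefficient.
The following is Castelnuovo's lemma; see \cite{EP} for background.

\begin{lemma}\label{lem:castelnuovo}
An arc of $2d+1$ points in dimension $d\ge2$ with two independent quadratic
relations is classical. In particular, this holds if two different
$2d$-subsets are self-associated.
\end{lemma}

\begin{proof}
Let $c,c'$ be the relations and fix a basis $B$. The $d+1$ points outside $B$
support a linear relation $\pi$ with no zero coefficient, and $\pi$ is
orthogonal to every column of $(m_{ab})$.

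Fix $b\in B$. The $(b,b')$ entries of the two quadratic relations show that
$(c_am_{ab})_{a\notin B}$ and $(c'_am_{ab})_{a\notin B}$ are orthogonal to the
$d-1$ columns with $b'\ne b$. These two vectors are independent, because no
nonzero quadratic relation is supported on $B$. They therefore span the
orthogonal complement of those columns, which contains $\pi$. Thus
\[
m_{ab}^{-1}=(\alpha_bc_a+\beta_bc'_a)/\pi_a
\]
for some scalars $\alpha_b,\beta_b$, and Lemma~\ref{lem:cauchy} applies.
\end{proof}

\section{Residue Functionals of an Arc}\label{sec:functionals}
In this section, we construct the functionals on which the proof is based.

From here to the end of Section~\ref{sec:quadratic}, $q$ is odd,
$3\le k\le(q+1)/2$, and $(v_a)_{a\in A}$ is a $(q+1)$-arc in $\F_q^k$. Put
\[
S=\F_q[X_1,\ldots,X_k],\qquad x_a=\sum_{i=1}^kv_{a,i}X_i\in S.
\]
A subscript on a graded ring denotes a homogeneous component.
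For $\mu\in\Z^A$, write $|\mu|=\sum_a\mu_a$, and let $\eps_a$ be the unit vector
at $a$. Inequalities between vectors are meant coordinatewise.
For a set $I$, we write $w_I=\prod_{a\in I}w_a$ and $z_I=\prod_{a\in I}z_a$.

\subsection{A Pairing Supported on the Vertices}

Let
\[
W=\F_q[w_a:a\in A]\Big/\Bigl(\sum_av_{a,i}w_a:1\le i\le k\Bigr).
\]
This is a polynomial ring in $q+1-k$ variables, and
\begin{equation}\label{eq:W}
\sum_{a\in A}x_a(\eta)w_a=0\qquad(\eta\in\F_q^k).
\end{equation}
For a $(k-1)$-set $C=\{c_1,\ldots,c_{k-1}\}\subseteq A$, define the
\emph{vertex} $h_C\in\F_q^k$ by
$x_a(h_C)=\det(v_{c_1},\ldots,v_{c_{k-1}},v_a)$. For $\phi\in S_{q-k}$, put
\[
\omega_C(\phi)=\frac{\phi(h_C)}{\prod_{a\notin C}x_a(h_C)}.
\]
This expression has degree $-2$ in $h_C$, so it does not depend on the order of $C$.

\begin{lemma}\label{lem:pairing}
There is a bilinear map $\Omega:W_{k-1}\times S_{q-k}\to\F_q$ such that
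\begin{enumerate}
\item $\Omega(w_C,\phi)=\omega_C(\phi)$ for every $(k-1)$-set $C$;
\item $\Omega(w_af,x_a\phi)=0$ for all $a\in A$, $f\in W_{k-2}$ and
$\phi\in S_{q-k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix distinct $a_0,a_1\in A$. We claim that, for $j\le k-1$, the space $W_j$ is
spanned by the $w_I$ with $|I|=j$ and $a_0,a_1\notin I$.
Take a monomial of degree $j$ that is not of this form, and let $R$ be the union
of its support with $\{a_0,a_1\}$. Then $|R|\le k$. Choose a factor $w_b$ that
is repeated or has $b\in\{a_0,a_1\}$. By \eqref{eq:W}, $w_b$ is a linear
combination of the $w_a$ with $a\notin R$. Substituting for this one factor
increases the number of distinct factors outside $\{a_0,a_1\}$, and the claim
follows by induction.

For $j=k-1$ there are $\binom{q-1}{k-1}=\dim W_{k-1}$ such monomials, so they
form a basis. Define $\Omega$ on this basis by (i).

Let $C_0$ be a $(k-2)$-set, and let $\eta\in\F_q^k$ satisfy $x_c(\eta)=0$ for
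all $c\in C_0$. Then
\begin{equation}\label{eq:line}
\sum_{c\notin C_0}x_c(\eta)\,\omega_{C_0\cup\{c\}}(\phi)=0.
\end{equation}
To see this, let $y_c$ be the image of $v_c$ in the plane
$\F_q^k/\langle v_b:b\in C_0\rangle$, and put $N=q+3-k$, the number of these
images. Both $x_c(\eta)$ and $h_{C_0\cup\{c\}}$ are linear in $y_c$.
Moreover $x_a(h_{C_0\cup\{c\}})=[y_c,y_a]$ for a suitable determinant on the
plane. So the left side of \eqref{eq:line} is
$\sum_c\Psi(y_c)/\prod_{a\ne c}[y_c,y_a]$ for a binary form $\Psi$ of degree
$N-2$. This sum vanishes by Lagrange interpolation.

By \eqref{eq:W}, the values $\Omega(w_C,\phi)$ also satisfy \eqref{eq:line}.
Suppose that $C$ contains $a_0$, say. Take $C_0=C\setminus\{a_0\}$, and choose
$\eta$ vanishing on $C_0\cup\{a_1\}$ but not at $a_0$. Then \eqref{eq:line}
expresses the value at $C$ through values at sets that meet $\{a_0,a_1\}$ in
fewer points. Hence (i) holds for every $C$.

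For (ii), the claim allows us to take $f=w_I$ with $a\notin I$.
Then (i) applies, and $x_a(h_{I\cup\{a\}})=0$.
\end{proof}

\subsection{Twisting by Frobenius}

Fix a $(k-1)$-set $C\subseteq A$. Change coordinates and rescale the vectors so that
\begin{equation}\label{eq:normalize}
\{x_c:c\in C\}=\{X_1,\ldots,X_{k-1}\},\qquad v_{a,k}=1\quad(a\notin C).
\end{equation}
We may then take $h_C=(0,\ldots,0,1)$, and $\omega_C(\phi)=\phi(h_C)$.

Let $\Gamma:S\to S$ be the $\F_q$-linear map that sends
$\prod_iX_i^{qn_i+q-1}$ to $\prod_iX_i^{n_i}$ and kills all other monomials.
It maps $S_{q^2-k}$ to $S_{q-k}$. The coefficients of $x_a$ lie in $\F_q$, so
$x_a^q=\sum_iv_{a,i}X_i^q$ and
\begin{equation}\label{eq:cartier}
\Gamma(x_a^qg)=x_a\Gamma(g)\qquad(g\in S).
\end{equation}

Let $\F_q[z]=\F_q[z_a:a\in A]$ and $e=\sum_az_a$.
For $\kappa\in\Z^A$ with $|\kappa|=2k-2$ and all $\kappa_a\le2$, define a linear
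functional on $\F_q[z]_{k-1}$ by
\begin{equation}\label{eq:lambda}
\lambda_\kappa(z^\mu)=
\Omega\Bigl(w^\mu,\ \Gamma\Bigl(\prod_{a\in A}x_a^{\,q-1-\kappa_a+\mu_a}\Bigr)\Bigr).
\end{equation}
The product has degree $(q+1)(q-1)-(2k-2)+(k-1)=q^2-k$, as required.
Negative entries of $\kappa$ are allowed.

\begin{proposition}\label{prop:lambda}
The functionals $\lambda_\kappa$ have the following properties.
\begin{enumerate}
\item $\lambda_\kappa(z^\mu)=0$ if $\mu_a>\max\{\kappa_a,0\}$ for some $a$.
\item $\lambda_\kappa(ey)=0$ for every $y\in\F_q[z]_{k-2}$.
\item If $|\nu|=2k-1$, all $\nu_a\le2$, and $\xi\in\cL_A$, then
$\sum_a\xi_a\lambda_{\nu-\eps_a}=0$.
\item If $\kappa_c=1$ for all $c\in C$, then $\lambda_\kappa(z_C)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i), $w_a$ divides $w^\mu$ and $x_a^q$ divides the product in
\eqref{eq:lambda}. Apply \eqref{eq:cartier} and Lemma~\ref{lem:pairing}(ii).

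Multiplying $z^\mu$ by $z_a$ multiplies $w^\mu$ by $w_a$ and the product by $x_a$.
So (ii) follows from the identity $\sum_aw_a\otimes x_a=0$ in $W\otimes S$.
Lowering the entry at $a$ by one multiplies the product by $x_a$.
So (iii) follows from $\sum_a\xi_ax_a=0$.

In (iv), the product is $(X_1\cdots X_{k-1})^{q-1}\psi$, where
$\psi=\prod_{a\notin C}x_a^{q-1-\kappa_a}$ has degree $q(q-k)+q-1$.
The value at $h_C$ of its image under $\Gamma$ is the coefficient of
$X_k^{\deg\psi}$ in $\psi$. By \eqref{eq:normalize}, this coefficient is $1$.
\end{proof}

\section{A Nonvanishing Theorem}\label{sec:nonvanishing}
In this section, we show that the functionals $\lambda_\kappa$ cannot all factor
through $e^{p-1}$.

\subsection{Strings and Active Pairs}

For a finite set $D$ and $\kappa\in\{0,1,2\}^D$, put
\[
N_\kappa=\F_q[z_a:a\in D]/(z_a^{\kappa_a+1}:a\in D).
\]
We regard it as a graded module over $\F_q[e]$, where $e$ acts as multiplication
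by $\sum_az_a$. Since $p\ge3$, we have $e^p=\sum_az_a^p=0$ on $N_\kappa$.
An element of degree $j$ has \emph{height} $2j-|\kappa|$.
A \emph{string} of length $l$ is a graded submodule with a basis
$y,ey,\ldots,e^{l-1}y$, where $e^ly=0$.
The next lemma is the Clebsch--Gordan rule in characteristic $p$; compare~\cite{AF}.

\begin{lemma}\label{lem:strings}
The module $N_\kappa$ is a direct sum of strings of length at most $p$, in which
every string of length $l<p$ runs from height $1-l$ to height $l-1$.
Consequently, for a homogeneous $y\in N_\kappa$:
\begin{enumerate}
\item if $y$ has height at least $1$ and $e^{p-1}y=0$, then $y\in eN_\kappa$;
\item if $y$ has height at least $p-1$ and $ey=0$, then $y\in e^{p-1}N_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tensoring a string of length $l$ with $\F_q[z]/(z^2)$ gives
$\F_q[s,z]/(s^l,z^2)$, with $e$ acting as $s+z$. If $l=p$, then $1$ and $z$
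generate two complementary strings of length $p$. If $l<p$, put $g=s-(l-1)z$. Then
\[
e^{j+1}\cdot1=s^{j+1}+(j+1)s^jz,\qquad e^jg=s^{j+1}+(j+1-l)s^jz .
\]
As $l\ne0$ in $\F_q$, the elements $1$ and $g$ generate complementary strings
of lengths $l+1$ and $l-1$. Both are symmetric about degree $l/2$.

By induction, the first assertion holds when all $\kappa_a\le1$.
The case $l=2$ shows that $\F_q[z]/(z^3)$ is a direct summand of
$(\F_q[z]/(z^2))^{\otimes2}$, starting in degree zero. Hence every $N_\kappa$ is
a graded direct summand of $(\F_q[z]/(z^2))^{\otimes|\kappa|}$, and the
Krull--Schmidt theorem gives the general case.

A string of length less than $p$ starts at height at most $0$ and ends at height
at most $p-2$. This proves (i) and (ii).
\end{proof}

\begin{definition}\label{def:active}
A \emph{profile} is a vector $\kappa\in\{0,1,2\}^A$ with $|\kappa|=2k-1$.
Write $T(\kappa)=\{a:\kappa_a=2\}$. If $\kappa_o=0$, then
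$\lambda_{\kappa-\eps_o}$ is a functional on $(N_\kappa)_{k-1}$ by
Proposition~\ref{prop:lambda}(i). The pair $(\kappa,o)$ is \emph{active} if this
functional is nonzero on the kernel of $e^{p-1}$.
\end{definition}

Thus $(\kappa,o)$ is inactive exactly when $\lambda_{\kappa-\eps_o}$ factors
through $e^{p-1}$. The functional kills the image of $e$, and degree $k-1$ is
height $-1$. A string of length less than $p$ that starts at this height has
length two. Therefore $(\kappa,o)$ is active if and only if
\begin{equation}\label{eq:active}
\lambda_{\kappa-\eps_o}(y)\ne0\quad\text{for some }y\in(N_\kappa)_{k-1}
\text{ with }e^2y=0.
\end{equation}

\begin{theorem}\label{thm:active}
Let $o\in A\setminus C$ and $T_0\subseteq A\setminus(C\cup\{o\})$.
Suppose that $p\ge5$ and $|T_0|=k-3$, or that $p=3$, $k\le q/3$ and
$T_0=\varnothing$. Then there is an active pair $(\kappa,o)$ with
$T(\kappa)\subseteq T_0$.
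\end{theorem}

For the rest of this section, put $K_o=0$, $K_a=2$ for $a\in T_0$, and $K_a=1$
for all other $a\in A$.

\subsection{Ladders}

For $\kappa_a\ge1$, let $\pi_a:N_\kappa\to N_{\kappa-\eps_a}$ be the quotient map.
Let $\iota_a$ denote contraction with the $a$-th coordinate on an exterior
algebra. Define
\[
\cK_i=\bigoplus_{\substack{0\le\kappa\le K\\|\kappa|=2k-1+i}}
N_\kappa\otimes\Lambda^i\cL_{\supp\kappa},
\qquad
d(y\otimes\xi)=\sum_{a\in\supp\kappa}\pi_a(y)\otimes\iota_a\xi .
\]
The map $\iota_a$ sends $\Lambda^i\cL_R$ into $\Lambda^{i-1}\cL_{R\setminus\{a\}}$,
so $d$ maps $\cK_i$ to $\cK_{i-1}$. It satisfies $d^2=0$, commutes with $e$, and
preserves the degree in $z$. We have $\cK_i=0$ for large $i$.

Let $\ell$ be the functional on the degree-$(k-1)$ part of $\cK_0$ that equals
$\lambda_{\kappa-\eps_o}$ on $N_\kappa$. Proposition~\ref{prop:lambda}(iii)
gives $\ell\circ d=0$.

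Put $s_i=1$ for even $i$ and $s_i=p-1$ for odd $i$. Put $t_0=0$ and
$t_{i+1}=t_i+s_i$, so that $t_{2j}=pj$ and $t_{2j+1}=pj+1$.
A \emph{ladder of degree $g$} in a complex of graded $\F_q[e]$-modules is a
sequence $(u_i)_{i\ge0}$, with $u_i$ of degree $g+t_i$ in the $i$-th term, such that
\[
e^{s_i}u_i=du_{i+1}\qquad(i\ge0).
\]

\begin{lemma}\label{lem:ladder-zero}
Suppose that $(\kappa,o)$ is inactive for every profile $\kappa\le K$.
Then $\ell(u_0)=0$ for every ladder $(u_i)$ of degree $k-1$ in $\cK$.
\end{lemma}

\begin{proof}
We construct functionals $\ell_i$ and $\psi_i$ on homogeneous parts of $\cK_i$ with
\[
\ell_0=\ell,\qquad\ell_{2j}=\psi_{2j}\circ e^{p-1},\qquad
\ell_{2j+1}=\psi_{2j+1}\circ e,\qquad\ell_{i+1}=\psi_i\circ d .
\]
The hypothesis provides $\psi_0$. Every $\ell_i$ satisfies $\ell_i\circ d=0$.
Since $d$ commutes with $e$, it follows that $\ell_{2j+1}\circ e^{p-1}=0$ and
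$\ell_{2j+2}\circ e=0$.

The functional $\ell_{2j+1}$ is defined in degree $k-2+p(j+1)$.
In $\cK_{2j+1}$ this is height $2p-4+2(p-1)j\ge p-1$.
By Lemma~\ref{lem:strings}(ii), $\ell_{2j+1}$ kills the kernel of $e$, so
$\psi_{2j+1}$ exists. For $j\ge1$, the functional $\ell_{2j}$ is defined in degree
$k-1+pj$. In $\cK_{2j}$ this is height $2(p-1)j-1\ge1$.
By Lemma~\ref{lem:strings}(i), $\ell_{2j}$ kills the kernel of $e^{p-1}$, so
$\psi_{2j}$ exists.

For a ladder we now have
\[
\ell_{2j}(u_{2j})=\psi_{2j}(e^{p-2}du_{2j+1})
=\ell_{2j+1}(e^{p-2}u_{2j+1})
=\psi_{2j+1}(du_{2j+2})=\ell_{2j+2}(u_{2j+2}).
\]
These values vanish for large $j$, so $\ell(u_0)=0$.
\end{proof}

It remains to construct a ladder with $\ell(u_0)\ne0$. We find one among the
multiples of $z_C$, where the complex no longer depends on the arc.

Let $D=A\setminus(C\cup\{o\})$. For $R\subseteq D$, let $V_R\subseteq\F_q^R$ be
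the subspace of vectors with coordinate sum zero. For $j\ge0$, define
\[
\cY^j_i=\bigoplus_\kappa N_\kappa\otimes\Lambda^iV_{\supp\kappa}
\ \subseteq\
\cZ^j_i=\bigoplus_\kappa N_\kappa\otimes\Lambda^i\F_q^{\supp\kappa}.
\]
Both sums run over $\kappa\in\Z^D$ with $0\le\kappa\le K|_D$ and $|\kappa|=j+i$.
The formula for $d$ makes $\cZ^j$ a complex and $\cY^j$ a subcomplex.
For an element $u$ of degree zero in $\cY^j_0=\cZ^j_0$, let $\sigma(u)\in\F_q$ be
the sum of its components.

For $\rho\in\Z^D$ with $0\le\rho\le K|_D$, put
\[
J(\rho)=\{a\in D:\rho_a<K_a\},\qquad m=|J(\rho)|,\qquad
m_1=\sum_{a\in J(\rho)}\rho_a .
\]

\begin{lemma}\label{lem:ladder-exists}
Suppose that
\begin{equation}\label{eq:H}
(p-2)m-m_1\ge|\rho|+p-1
\end{equation}
for every such $\rho$ with $|\rho|\le k-1$.
Then $\cY^k$ has a ladder of degree zero with $\sigma(u_0)=1$.
\end{lemma}

\begin{proof}
We first prove the following claim. If $j\le k-1$, then every ladder $(u_i)$ of
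degree zero in $\cZ^j$ can be written as
\begin{equation}\label{eq:boundary}
u_0=dy_1,\qquad u_i=e^{s_{i-1}}y_i+dy_{i+1}\quad(i\ge1),
\end{equation}
with $y_i\in\cZ^j_i$ of degree $t_{i-1}$.

The standard basis of $\Lambda^i\F_q^{\supp\kappa}$ is indexed by the $i$-subsets
$I\subseteq\supp\kappa$, and $d$ preserves the vector
$\rho=\kappa-\sum_{a\in I}\eps_a$. So $\cZ^j$ is a direct sum of complexes indexed
by the vectors $\rho$ with $|\rho|=j$, and we may treat one summand at a time.
This summand is the tensor product of the two-term complexes
\[
\F_q[z_a]/(z_a^{\rho_a+2})\longrightarrow\F_q[z_a]/(z_a^{\rho_a+1})
\qquad(a\in J(\rho))
\]
with the module $N_{K'}$, where $K'$ is the restriction of $K$ to
$D\setminus J(\rho)$. Each displayed map is onto, with kernel spanned by
$z_a^{\rho_a+1}$. Hence the summand is exact except at its last term, the $m$-th.
The kernel of $d$ there is
\[
H=\Bigl(\prod_{a\in J(\rho)}z_a^{\rho_a+1}\Bigr)N_{K'},
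\]
a copy of $N_{K'}$ with degrees raised by $m+m_1$. By \eqref{eq:H}, $m\ge2$.

By exactness, choose $y_1$ with $u_0=dy_1$. Suppose that $y_1,\ldots,y_i$ satisfy
\eqref{eq:boundary} up to the index $i-1$. Since $e^p=0$,
\[
d(u_i-e^{s_{i-1}}y_i)=e^{s_{i-1}}(u_{i-1}-dy_i)=0 .
\]
If $i<m$, exactness provides $y_{i+1}$. For $i=m$ we obtain an element
$u=u_m-e^{s_{m-1}}y_m$ of $H$, and $e^{s_m}u=du_{m+1}=0$.
As $|K'|=j-m_1$, its height in $N_{K'}$ is
\[
2(t_m-m-m_1)-(j-m_1)=
\begin{cases}
(p-2)m-m_1-j,&m\text{ even},\\
(p-2)m-m_1-j-(p-2),&m\text{ odd}.
\end{cases}
\]
By \eqref{eq:H}, this is at least $p-1$ in the first case and at least $1$ in
the second. Lemma~\ref{lem:strings} gives $u=e^{s_{m-1}}u'$ with $u'\in H$.
Replace $y_m$ by $y_m+u'$, which does not change $dy_m$, and put $y_i=0$ for
$i>m$. This proves the claim.

We now construct the required ladder in $\cY^j$ for $j=0,1,\ldots,k$ in turn.
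For $j=0$, take $u_0=1\in N_0=\F_q$ and $u_i=0$ for $i\ge1$.
Given a ladder in $\cY^j$ with $j<k$ and $\sigma(u_0)=1$, write it as in
\eqref{eq:boundary}. The contraction $\iota=\sum_{a\in D}\iota_a$ maps
$\cZ^j_{i+1}$ to $\cY^{j+1}_i$. It kills $\cY^j$, commutes with $e$, and
anticommutes with $d$. Applying it to the formula for $u_{i+1}$ gives
\[
0=e^{s_i}\iota y_{i+1}-d\,\iota y_{i+2}.
\]
So $u'_i=\iota y_{i+1}$ is a ladder of degree zero in $\cY^{j+1}$.
Finally, $\sigma(u_0')=\sigma(\iota y_1)=\sigma(dy_1)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:active}]
We have $|D|=q+1-k$. If $p\ge5$, then $\sum_{a\in D}K_a=q-2$.

Suppose first that $q=p\ge5$. Since $q-2\ge k$, there is a profile $\kappa\le K$
that equals $1$ on $C$. As $p\ge2k-1>k+1$, the degree $k+p-2$ exceeds $|\kappa|$.
So $e^{p-1}$ kills all of $(N_\kappa)_{k-1}$, and $(\kappa,o)$ is active by
Proposition~\ref{prop:lambda}(iv).

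In the other cases we verify \eqref{eq:H}. Let $j=|\rho|\le k-1$.
If $p=3$, then $m_1=0$ and $m=q+1-k-j$. Since $q\ge3k$, we have $m\ge j+2$, which
is \eqref{eq:H}. If $p\ge5$ and $q\ge p^2$, then
\[
q-2-j=\sum_{a\in J(\rho)}(K_a-\rho_a)\le2m-m_1 .
\]
Using $j\le(q-1)/2$, we obtain
\[
(p-2)m-m_1\ge\frac{p-2}2(2m-m_1)\ge\frac{(p-2)(q-3)}4
>\frac{q-1}2+p-2\ge j+p-2 .
\]
The strict inequality is equivalent to $(p-4)q>7p-16$, which holds because
$(p-4)q\ge p^2$. Both ends are integers, so \eqref{eq:H} follows.

By \eqref{eq:normalize}, restriction to $R\subseteq D$ is an isomorphism
$\cL_{C\cup R}\to V_R$. Denote its inverse, and the induced map on exterior
powers, by $\xi\mapsto\hat\xi$. Extend each $\kappa\in\Z^D$ by $1$ on $C$ and by
$0$ at $o$, and define
\[
\cY^k\longrightarrow\cK,\qquad y\otimes\xi\longmapsto z_Cy\otimes\hat\xi .
\]
For $c\in C$, both $\pi_c$ and multiplication by $z_c$ kill $z_Cy$.
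So this map commutes with $d$ and $e$. By Proposition~\ref{prop:lambda}(iv),
its composite with $\ell$ is $\sigma$. Lemma~\ref{lem:ladder-exists} therefore
gives a ladder of degree $k-1$ in $\cK$ with $\ell(u_0)=1$.
By Lemma~\ref{lem:ladder-zero}, some profile $\kappa\le K$ gives an active pair.
\end{proof}

\section{From Active Pairs to Self-Associated Sets}\label{sec:quadratic}
In this section, we show that an active pair gives a quadratic relation, and that
one active pair gives many others.

\subsection{The Quadratic Relation}

Write $\partial_a=\partial/\partial z_a$. For $\rho\in\Z^A$, define a linear
operator on $\F_q[z]$ by
\[
f_\rho z^\mu=\sum_a\mu_a(\rho_a-\mu_a+1)z^{\mu-\eps_a}.
\]
If $\rho\ge0$, it preserves the defining ideal of $N_\rho$, and it is the usual
$\mathfrak{sl}_2$ lowering operator there. A direct calculation gives
\begin{equation}\label{eq:sl2}
f_{\rho-\eps_a}=f_\rho-\partial_a,\qquad
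f_\rho(ey)=ef_\rho y+(|\rho|-2\deg y)\,y
\end{equation}
for homogeneous $y$.

\begin{proposition}\label{prop:self}
Let $(\kappa,o)$ be active, with $|T(\kappa)|\le k-2$. Put $T=T(\kappa)$ and
$E=\{a:\kappa_a=1\}\cup\{o\}$. Then $E$ is a self-associated subset of the
projection $A/T$.
\end{proposition}

\begin{proof}
Put $k'=k-|T|$ and $\nu=\kappa+\eps_o$. Then $|\nu|=2k$, $\supp\nu=E\cup T$ and
$|E|=2k'$. Choose $y_1$ as in \eqref{eq:active}, written without $z_o$.
Put $e'=e-z_o$ and $y=(z_o-e')y_1$. In $N_\nu$ we have
\[
ey=(z_o^2-e'^2)y_1=0 .
\]
Represent $y$ by a combination of monomials $z^\mu$ of degree $k$ with $\mu\le\nu$.
For $a\in E$, put
\[
c_a=\lambda_{\nu-2\eps_a}(\partial_ay).
\]
Then $c_o=\lambda_{\kappa-\eps_o}(y_1)\ne0$. We evaluate
\[
G_{ab}=\lambda_{\nu-\eps_a-\eps_b}(f_{\nu-\eps_a-\eps_b}\,y)
\qquad(a,b\in E\cup T).
\]

Suppose first that $\rho=\nu-\eps_a-\eps_b\ge0$. The image of $y$ in $N_\rho$ has
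height $2$ and is killed by $e$. By Lemma~\ref{lem:strings}(i), it equals $eu$ for
some $u$ of degree $k-1$. Since $|\rho|=2k-2$, \eqref{eq:sl2} gives
$f_\rho y=ef_\rho u$ in $N_\rho$. Hence $G_{ab}=0$ by
Proposition~\ref{prop:lambda}(ii).

The only other case is $a=b\in E$. The coefficient of $z_a$ in the equation $ey=0$
shows that $y=-e\,\partial_ay$ in $N_{\nu-\eps_a}$. Since $|\nu-\eps_a|=2k-1$,
\eqref{eq:sl2} gives, in that ring,
\[
f_{\nu-2\eps_a}y=f_{\nu-\eps_a}y-\partial_ay
=-ef_{\nu-\eps_a}\partial_ay-2\,\partial_ay .
\]
The functional $\lambda_{\nu-2\eps_a}$ is defined on $N_{\nu-\eps_a}$ and kills
the image of $e$. Hence $G_{aa}=-2c_a$.

Now let $\xi,\xi'\in\cL_{E\cup T}$. By \eqref{eq:sl2},
\[
\sum_{a,b}\xi_a\xi'_bG_{ab}
=\sum_{a,b}\xi_a\xi'_b\,\lambda_{\nu-\eps_a-\eps_b}(f_\nu y-\partial_ay)
-\sum_{a,b}\xi_a\xi'_b\,\lambda_{\nu-\eps_a-\eps_b}(\partial_by).
\]
By Proposition~\ref{prop:lambda}(iii), the first sum vanishes on summing over $b$,
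and the second on summing over $a$. As $q$ is odd, we conclude that
\begin{equation}\label{eq:orth}
\sum_{a\in E}c_a\xi_a\xi'_a=0\qquad(\xi,\xi'\in\cL_{E\cup T}).
\end{equation}

The restrictions of these relations to $E$ form the space $\cL'$ of all linear
relations on the projected arc $E$. This arc has $2k'$ points in dimension $k'$,
so $\cL'$ and its space of codewords both have dimension $k'$.
By \eqref{eq:orth}, $(c_a\xi_a)_{a\in E}$ is a codeword for every $\xi\in\cL'$.

Suppose that $c_b=0$ for some $b\in E$. Take $\xi$ whose support has $k'+1$ points
and contains $o$ and $b$. Then $(c_a\xi_a)$ is a nonzero codeword with at least
$k'$ zeros, which is impossible. So all $c_a$ are nonzero, and multiplication by
$c$ maps $\cL'$ onto the space of codewords. It follows that
$\sum_ac_a^{-1}\eta_a\eta'_a=0$ for all codewords $\eta,\eta'$.
Thus $(c_a^{-1})_{a\in E}$ is a quadratic relation with no zero coefficient.
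\end{proof}

\subsection{An Exchange Lemma}

\begin{lemma}\label{lem:exchange}
Let $p\ge5$, let $(\kappa,o)$ be active, and let $u\ne o$ satisfy $\kappa_u\le1$.
Then every $k$-subset $B$ of $(\supp\kappa)\setminus\{u\}$ contains an index $b$
such that $(\kappa+\eps_u-\eps_b,o)$ is active.
\end{lemma}

\begin{proof}
Put $\hat\kappa=\kappa+\eps_u$, and choose $y$ as in \eqref{eq:active}.
We first lift $y$ to an element of $N_{\hat\kappa}$ that is killed by $e^{p-1}$.

The kernel of $N_{\hat\kappa}\to N_\kappa$ is $z_u^{\kappa_u+1}N_{\kappa'}$, where
$\kappa'$ is $\kappa$ with its entry at $u$ replaced by zero. For any homogeneous
lift $\hat y$ we therefore have $e^2\hat y=z_u^{\kappa_u+1}g$, where
$g\in N_{\kappa'}$ has degree $k-\kappa_u$ and height $1-\kappa_u\ge0$.
Since $e^p\hat y=0$, the element $e^{p-3}g$ is killed by $e$.
Its height is at least $2p-6$, and $2p-6\ge p-1$ because $p\ge5$.
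By Lemma~\ref{lem:strings}(ii), $e^{p-3}g=e^{p-1}g'$ for some $g'$.
Replacing $\hat y$ by $\hat y-z_u^{\kappa_u+1}g'$ gives $e^{p-1}\hat y=0$.

Let $\xi$ be a nonzero relation supported on $B\cup\{u\}$.
By Proposition~\ref{prop:lambda}(iii),
\[
\sum_{b\in B}\xi_b\,\lambda_{\hat\kappa-\eps_b-\eps_o}(\hat y)
=-\xi_u\,\lambda_{\kappa-\eps_o}(y)\ne0 .
\]
Some term on the left is nonzero. For that $b$, the image of $\hat y$ in
$N_{\hat\kappa-\eps_b}$ shows that $(\hat\kappa-\eps_b,o)$ is active.
\end{proof}

\section{Completion of the Classification}\label{sec:completion}
In this section, we combine the nonvanishing theorem with the quadratic relations.
In the next two propositions, $A$ is a $(q+1)$-arc in dimension $k$.

\begin{proposition}\label{prop:projection}
Let $p\ge5$ and $4\le k\le(q+1)/2$. Every $(k-3)$-subset $T_0\subseteq A$ contains
a set $T$ such that $A/T$ is classical.
\end{proposition}

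\begin{proof}
Since $q+1\ge2k$, we can choose a $(k-1)$-set $C$ and an index $o$ such that $C$,
$\{o\}$ and $T_0$ are pairwise disjoint. Normalize as in \eqref{eq:normalize}.
Theorem~\ref{thm:active} gives an active pair $(\kappa,o)$ with
$T(\kappa)\subseteq T_0$. Every profile with $T(\kappa)\subseteq T_0$ has
\[
|\supp\kappa|=2k-1-|T(\kappa)|\ge k+2,
\]
so Lemma~\ref{lem:exchange} can always be applied.

We may assume that $T(\kappa)$ is nonempty. Indeed, if it is empty, fix
$u\in T_0$ and apply Lemma~\ref{lem:exchange} with this $u$ once or twice.
The result is an active pair whose only entry equal to two is at $u$.

Among the active pairs $(\kappa,o)$ with $\varnothing\ne T(\kappa)\subseteq T_0$,
choose one for which $T=T(\kappa)$ is smallest. Put $k'=k-|T|\ge3$ and
$E=\{a:\kappa_a=1\}\cup\{o\}$. By Proposition~\ref{prop:self}, the $2k'$ points of
$E$ are self-associated in $A/T$. Since $|E\cup T|=2k-|T|<q+1$, there are indices
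outside $E\cup T$. Let $u$ be any one of them.

Choose a $k$-subset $B\subseteq\supp\kappa$. If $|T|=1$, choose it disjoint from
$T$. Lemma~\ref{lem:exchange} gives $b\in B$ such that
$(\kappa+\eps_u-\eps_b,o)$ is active. We have $b\notin T$, by the choice of $B$ if
$|T|=1$ and by minimality if $|T|\ge2$. So the new profile has the same set $T$.
Proposition~\ref{prop:self} shows that $(E\cup\{u\})\setminus\{b\}$ is also
self-associated in $A/T$. By Lemma~\ref{lem:castelnuovo}, $E\cup\{u\}$ is
classical in $A/T$.

These classical sets cover $A/T$, and they all contain the $2k'\ge k'+2$ points of
$E$. Corollary~\ref{cor:glue}(i) completes the proof.
\end{proof}

In characteristic three, the larger number of points takes the place of the
exchange lemma.

\begin{proposition}\label{prop:three}
If $p=3$ and $3\le k\le q/3$, then $A$ is classical.
\end{proposition}

\begin{proof}
Let $o\in A$, choose $C$ not containing $o$, and normalize as in
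\eqref{eq:normalize}. Theorem~\ref{thm:active} gives an active pair $(\kappa,o)$
in which $\kappa$ is the indicator vector of a $(2k-1)$-set $E_0$.
Choose a polynomial $y$ that represents an element as in \eqref{eq:active}.

By Proposition~\ref{prop:lambda}(iii), the vector
$(\lambda_{\kappa-\eps_a}(y))_{a\in A}$ is a codeword. It is nonzero at $o$, so it
has at most $k-1$ zeros. Hence the set
\[
A_o=E_0\cup\{a\notin E_0:\lambda_{\kappa-\eps_a}(y)\ne0\}
\]
contains $o$ and has at least $q+2-k$ points. At least $q+3-3k\ge3$ of them lie
outside $E_0$.

For each $a\in A_o\setminus E_0$ the pair $(\kappa,a)$ is active, so
$E_0\cup\{a\}$ is self-associated by Proposition~\ref{prop:self}.
By Lemma~\ref{lem:castelnuovo}, $E_0$ together with any two such points is
classical. Since $|E_0|\ge k+2$, Corollary~\ref{cor:glue}(i) shows that $A_o$ is
classical.

The sets $A_o$ cover $A$, and any two of them share at least $q+3-2k\ge k+2$
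points. So $A$ is classical, again by Corollary~\ref{cor:glue}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A classical $(q+1)$-arc is a whole normal rational curve, so it suffices to show
that $A$ is classical. By Corollary~\ref{cor:glue}(ii), we may assume that
$k\le(q+1)/2$. The case $k=2$ is trivial, and the case $k=3$ is Segre's theorem.
For $p=3$, Proposition~\ref{prop:three} applies.

Let $p\ge5$ and $k\ge4$. Fix a $k$-subset $B\subseteq A$ and three elements
$b_1,b_2,b_3\in B$. Proposition~\ref{prop:projection} gives a set
$T\subseteq B\setminus\{b_1,b_2,b_3\}$ such that $A/T$ is classical.
The matrix of $A/T$ for the basis $B\setminus T$ consists of the columns of $M_B$
indexed by $B\setminus T$. By Lemma~\ref{lem:cauchy}, the columns $b_1,b_2,b_3$ of
$M_B$ are therefore dependent. These three columns were arbitrary, so $M_B$ has
rank at most two. Lemma~\ref{lem:cauchy} now shows that $A$ is classical.
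\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mds}]
Suppose that $n\ge q+2$. By puncturing and shortening, we may assume that $n=q+2$
and $2\le k\le q$. By duality, we may assume that $k\le(q+1)/2$, and then
$k\le q-2$. Two different $(q+1)$-subsets of the arc are classical by
Theorem~\ref{thm:main}, and they share $q\ge k+2$ points.
By Corollary~\ref{cor:glue}(i), all $q+2$ points lie on a normal rational curve.
This is impossible, since the curve has only $q+1$ points.
\end{proof}

\section{Concluding Remarks}
We have shown that, in characteristic at least five, the projective
Reed--Solomon codes are the only nontrivial linear MDS codes of length $q+1$, and
that no longer ones exist. Together with the theorem of Chen and
Huang~\cite{CHmds} for even $q$, this leaves the MDS conjecture open only in
characteristic three.

For $p=3$, our classification does not reach the dimensions
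$q/3<k<2q/3+1$, and it adds nothing to Fan's range for the MDS conjecture.
The hypothesis $p\ge5$ enters twice. It allows points of multiplicity two to help
in the inequality \eqref{eq:H}, and it is needed for the lift in
Lemma~\ref{lem:exchange}. When $p=3$, the module $\F_q[z]/(z^3)$ is a string of
length $p$, so a profile with an entry equal to two is never active.
The formula \eqref{eq:lambda} makes sense for multiplicities up to $q-1$, and
these may supply what is missing. They would require a new argument, since $e^p$
no longer vanishes there.

It is also natural to ask whether the method classifies arcs with $q$ points.
This is part of Segre's question on which arcs lie on normal rational curves.
It would bear on the deep holes of primitive Reed--Solomon codes, one of the
problems raised in~\cite{Fang}.

\end{document}
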